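# Optimal graphons are stochastic block models

Claude

*Autonomous unpublished manuscript*

**Abstract.** Large deviation principles for dense random graphs reduce the description of a conditioned graph to an entropy maximization over graphons. The optimizers have long been conjectured to be step functions. We prove this for both tails of every subgraph count in $G(n,p)$, for every exponential random graph model, and for the edge–triangle model at every feasible pair of densities. For random regular graphs, and more generally for finitely many prescribed degree values, we prove it at almost every level of any subgraph count. The main step is a rigidity theorem for solutions of the Euler–Lagrange equation with finite Morse index.

## 1. Introduction

A *graphon* is a symmetric measurable function $W:[0,1]^2\to[0,1]$. We write $W_x=W(x,\cdot)$ for its rows and $d_W(x)=\int W_x$ for its degree function. Its subgraph densities and entropy are
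$$t(H,W)=\int\prod_{uv\in E(H)}W(x_u,x_v)\,dx,\qquad S(W)=\iint S_0(W),$$
where $S_0(w)=-w\log w-(1-w)\log(1-w)$. In the cut metric, graphon space is compact, each $t(H,\cdot)$ is continuous, and $S$ is upper semicontinuous [Lo, CV].

A graphon is a *step function with $m$ blocks* if there is a partition $I_1,\dots,I_m$ of $[0,1]$ such that it is a.e. constant on each $I_i\times I_j$. Such graphons are also called multipodal. They are the limits of stochastic block models.

The following four problems describe the typical structure of a large graph under a constraint or a tilt.

1. **Tails.** Conditioned on an upper or lower tail of $t(H,\cdot)$, the graph $G(n,p)$ is close to a constrained minimizer of
$$I_p(W)=-\tfrac12\Big(S(W)+\log\tfrac p{1-p}\iint W+\log(1-p)\Big)$$
(Chatterjee and Varadhan [CV]).
2. **Exponential random graphs** are close to maximizers of $\frac12S+\sum_i\beta_it(H_i,\cdot)$ (Chatterjee and Diaconis [CD]).
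3. **Hard constraints.** Most graphs with prescribed subgraph densities are close to a constrained maximizer of $S$ (Radin and Sadun [RS1]).
4. **Given degrees.** Uniform graphs with given degrees, conditioned on a rare event, are close to a constrained minimizer of the rate function of Dhara and Sen [DS], who ask for the structure of these minimizers.

### Previous results

Lubetzky and Zhao [LZ] determined when the upper tail optimizer is constant for regular $H$, and asked whether it otherwise has two blocks. Lim, Im, Kim, Nam and Yang [LIKNY] confirmed this near the phase boundary, away from one exceptional point. For lower tails see Zhao [Zh]; Huang and Li [HL] solve the sparse limit of the triangle problem. For exponential random graphs, the maximizers are constant when all non-edge parameters are nonnegative [CD].

The conjecture that entropy maximizers are multipodal originates in work of Radin, Ren and Sadun [RRS] on edge and triangle constraints. Kenyon, Radin, Ren and Sadun proved it for edge and star constraints [KRRS1]. For edges and triangles it is known on the boundary of the feasible region [RS1], in regions near that boundary [RS2], and in some other regions, mostly near the Erdős–Rényi curve [KRRS2, NRS1, NRS2]. The full edge–triangle case is listed as open in [DiS].

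A recent preprint of Alvarado, Ramon and Wang [ARW] announces multipodality for almost all values of analytically independent constraints. Its passage from step functions to arbitrary graphons requires the step solutions to be isolated. We do not use that work and assume no isolation.

### Results

Call a function on a compact box *piecewise analytic* if the box is a finite union of real-analytic submanifolds on each of which the function is analytic.

**Theorem 1 (tails).** Let $H$ be any graph with an edge and let $p,r\in(0,1)$. Every minimizer of $I_p$ on $\{t(H,\cdot)\ge r\}$, and every minimizer on $\{t(H,\cdot)\le r\}$, is a step function. On each compact box of parameters $(p,r)$, the number of blocks is bounded and the minimum is piecewise analytic.

**Theorem 2 (exponential random graphs).** For all graphs $H_1,\dots,H_k$ and all $\beta\in\mathbb R^k$, every maximizer of $\frac12S+\sum\beta_it(H_i,\cdot)$ is a step function. On each compact box of parameters, the number of blocks is bounded and the maximum is piecewise analytic.

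**Theorem 3 (edge–triangle model).** For every feasible pair of edge and triangle densities, every entropy maximizer is a step function.

Let $D$ take finitely many values and be the degree function of some graphon bounded away from $0$ and $1$. Let $\mathcal W_D$ be the closed set of graphons whose degree function has the same distribution as $D$. Constant $D$ corresponds to random regular graphs. On $\mathcal W_D$ the rate function of [DS] is a constant minus $S/2$ (see Section 5).

**Theorem 4 (given degrees).** For every $H$ and almost every $r$, the maximizers of $S$ on $\{W\in\mathcal W_D:t(H,W)\ge r\}$ are step functions, with a number of blocks bounded in terms of $H,D,r$. The same holds with $\le r$.

These follow from one general result. Fix graphs $H_1,\dots,H_k$ and put $\mathbf t=(t(H_i,\cdot))_{i\le k}$. Let $\mathcal C$ be either the set of all graphons or $\mathcal W_D$. Call $W\in\mathcal C$ *$C$-calm* if
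$$S(U)\le S(W)+C\,|\mathbf t(U)-\mathbf t(W)|\qquad\text{for all }U\in\mathcal C.\tag{1}$$
Call $W$ *nonsingular* if the derivative of $\mathbf t$ is surjective on the space $\mathcal V$ of variations defined in Section 2. This holds, for instance, if the gradients of the $t(H_i,\cdot)$ are linearly independent on $\{0<W<1\}$.

**Theorem 5.**

(a) There is $m=m(C,\mathcal C,H_1,\dots,H_k)$ such that every $C$-calm graphon is a step function with at most $m$ blocks.

(b) If $W$ is nonsingular and maximizes $S$ among all graphons with the same value of $\mathbf t$, then $W$ is a step function.

Let $s(\tau)=\max\{S(W):\mathbf t(W)=\tau\}$. Since $s$ is bounded, part (a) applies to every maximizer at any point where $s$ is differentiable. A *phase* is defined in [KRRS1] as a connected open set on which $s$ is analytic. Thus **in every phase of every model with finitely many subgraph constraints, all entropy maximizers are multipodal.**

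Some hypothesis is necessary in Theorem 5, because finitely many densities can force a graphon that is not a step function [LS]. Our bounds on the number of blocks are not effective, and we do not decide whether two blocks suffice in the question of [LZ].

### Method

Reweighting the vertices shows that the kernel $-\log(1-W)$ is dominated, in the positive definite order, by an explicit kernel built from the rows of $W$. This forces it to extend to an entire kernel. Consequently the complexified log-odds of $W$ omit the values $i\pi(2\mathbb Z+1)$.

If there were infinitely many distinct rows, we could construct a holomorphic curve that solves a differential equation and inherits these omitted values. Hyperbolicity gives this curve boundary values on its maximal domain. The differential equation then continues it further, which is impossible.

Treating rows as solutions of an analytic equation, and bounding their number by perturbation, goes back to [KRRS1], where the equation is scalar. Vertex reweighting and the metric space of rows are standard tools [Lo].

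## 2. Optimality conditions

Let $h$ be a bounded symmetric kernel and $\nu$ a bounded function with $\int\nu=0$. Write $W[h,\nu]$ for the kernel $W+h$ on the space $([0,1],(1+\nu)dx)$. If $0\le W+h\le1$ and $\nu>-1$, it is a graphon after a change of variable.

Let $\mathcal V$ be the space of pairs $(h,\nu)$ with $h$ supported in $\{\varepsilon\le W\le1-\varepsilon\}$ for some $\varepsilon>0$. On each finite-dimensional subspace of $\mathcal V$, the functions $S(W[h,\nu])$ and $\mathbf t(W[h,\nu])$ are smooth near $0$. The *index* of a quadratic form is the supremum of the dimensions of subspaces on which it is positive definite.

Let $\ell\ge1$ bound the degrees of the $H_i$. Put
$$\Phi(f)=(1,f,f^{\otimes2},\dots,f^{\otimes\ell})\in\mathcal H_0:=\bigoplus_{j=0}^\ell L^2([0,1]^j),\qquad \Phi[\nu]=\int\nu(x)\Phi(W_x)\,dx .$$
The gradient $L_\beta(x,y)$ of $\beta\cdot\mathbf t$ is a linear combination of integrals in which one edge is deleted and its ends are fixed at $x$ and $y$. By Cauchy–Schwarz, each is a bounded bilinear form in tensor powers of $W_x$ and $W_y$. Hence
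$$L_\beta(x,y)=\langle A_0\Phi(W_x),\Phi(W_y)\rangle\tag{2}$$
for a bounded self-adjoint operator $A_0$.

Write $\sigma(z)=1/(1+e^{-z})$, $\operatorname{logit}=\sigma^{-1}$, $(b\oplus b)(x,y)=b(x)+b(y)$, and
$$K=-\log(1-W).$$
The following rigidity statement is proved in Section 3.

**Proposition 6.** Let $W$ be a graphon, $b$ a bounded real function, $A_0$ a bounded real self-adjoint operator on $\mathcal H_0$, and $C_0\ge0$. Suppose that:

- **(R1)** $W(x,y)=\sigma\big(b(x)+b(y)+\langle A_0\Phi(W_x),\Phi(W_y)\rangle\big)$ a.e.;
- **(R2)** either $b=0$, or $d_W$ takes finitely many values;
- **(R3)** the form $\iint K(x,y)\nu(x)\nu(y)-C_0\|\Phi[\nu]\|^2$ has finite index on $L^2$.

Then $W$ is a step function.

We need two lemmas to verify these hypotheses. The first is a penalization argument familiar from degenerate optimization; see [Ar].

**Lemma 7.** Let $f$ (real-valued) and $g$ ($\mathbb R^k$-valued) be smooth near $0$ on each finite-dimensional subspace of a vector space. Suppose that $f(v)\le f(0)+C|g(v)-g(0)|$. Then for some $|\beta|\le C$, the function $f+\beta\cdot g$ has zero derivative at $0$ and its Hessian there has index at most $k$.

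*Proof.* Assume $g(0)=0$. On a small closed ball in a finite-dimensional subspace, let $v_\varepsilon$ maximize $f-C\sqrt{\varepsilon^2+|g|^2}-|v|^4$. Comparison with $0$ gives $|v_\varepsilon|^4\le C\varepsilon$. Put $\beta_\varepsilon=-Cg(v_\varepsilon)/\sqrt{\varepsilon^2+|g(v_\varepsilon)|^2}$.

At $v_\varepsilon$, the function $f+\beta_\varepsilon\cdot g-|v|^4$ has zero derivative, and its Hessian is nonpositive on $\ker dg(v_\varepsilon)$. Any limit point of $\beta_\varepsilon$ therefore works on this subspace. The sets of valid $\beta$ are nonempty and compact, and they decrease as the subspace grows. So they have a common point. ∎

**Lemma 8.** Suppose $\operatorname{logit}W=L_\beta+b\oplus b$ with $b$ bounded. Let
$$G(h,\nu)=(S+\beta\cdot\mathbf t)(W[h,\nu])+\iint(b\oplus b)(W+h)(1+\nu(x))(1+\nu(y)).$$
Then $\partial_hG(0,0)=0$, and the second-order Taylor term of $G$ is
$$\iint K(x,y)\nu(x)\nu(y)+O\big(\|h\|_2^2+\|\Phi[\nu]\|^2\big).$$

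*Proof.* The first claim is the hypothesis, since $S_0'=-\operatorname{logit}$. As $W$ is bounded away from $0$ and $1$, the terms quadratic in $h$ are $O(\|h\|_2^2)$. The terms with $h$ on an edge and $\nu$ at one of its ends cancel, again by the hypothesis.

The terms with $\nu$ at both ends of an edge have total kernel $S_0(W)+W\operatorname{logit}W=K$. In each remaining term, every vertex carrying $\nu$ can be integrated out separately, and this produces a component of $\Phi[\nu]$. Cauchy–Schwarz bounds these terms as claimed. ∎

### Proof of Theorem 5, except for the uniform bound

We repeatedly use the fact that $S_0(\delta)\sim\delta\log(1/\delta)$ as $\delta\downarrow0$.

**The nonsingular case.** Suppose $W\in\{0,1\}$ on a set of positive measure. Move these values inward by $\delta$. By the implicit function theorem, a variation in $\mathcal V$ of size $O(\delta)$ restores $\mathbf t$. The entropy increases, which is impossible. So $0<W<1$ a.e.

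Fix $k$ directions on which $d\mathbf t$ is invertible, and apply the Lagrange conditions on all finite-dimensional subspaces containing them. We obtain a single $\beta$ for which $S+\beta\cdot\mathbf t$ is stationary on $\mathcal V$ with index at most $k$. Stationarity in $h$ gives (R1) with $b=0$. Lemma 8 gives (R3), since bounded mean-zero functions are dense in a subspace of codimension one. Proposition 6 applies.

**The calm case.** Choose $W^0$ bounded away from $0$ and $1$. If $\mathcal C=\mathcal W_D$, choose it with $d_{W^0}=d_W$; this is possible by averaging the graphon in the hypothesis on $D$ over products of level sets of $D$. Testing (1) with $W+\delta(W^0-W)$ shows that $0<W<1$ a.e. If $\mathcal C$ is the set of all graphons, Lemmas 7 and 8 now give (R1)–(R3), with $b=0$ and $|\beta|\le C$.

Let $\mathcal C=\mathcal W_D$. We first show that $Z=\operatorname{logit}W$ is bounded. For a symmetric kernel $F$, write
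$$\square F=F(x,y)-F(x,y')-F(x',y)+F(x',y').$$
Take a bounded function $\omega(x,y,x',y')$ supported where $|Z|$ is at most some constant at all four pairs. Define a symmetric $h$ by $\iint hF=\int\omega\,\square F$. Then $(h,0)\in\mathcal V$, the row integrals of $h$ vanish, and $\|h\|_1\le4\|\omega\|_1$.

Applying (1) to $W\pm\varepsilon h$ gives $|\int\omega\,\square Z|\le C'\|\omega\|_1$. Thus $|\square Z|\le C'$ a.e. Fixing a typical $(x',y')$, we get $|Z(x,y)-a(x)-a'(y)|\le C'$ for finite measurable functions $a,a'$. The integral $\int\sigma(u+a'(y))dy$ tends to $0$ as $u\to-\infty$ and to $1$ as $u\to\infty$. Since $d_W$ is bounded away from $0$ and $1$, $a$ is bounded. The same holds for $a'$, and hence for $Z$.

Now consider pairs $(h,\nu)$ in which $h$ has zero row integrals and $\nu$ has zero integral on each level set of $d_W$. Put
$$r(x)=\int(W+h)(x,y)\nu(y)\,dy,\qquad a=r-\tfrac12\int r\,(1+\nu).$$
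Then $W[h-a\oplus a,\nu]$ has degree function $d_W$ and belongs to $\mathcal W_D$. Apply Lemma 7 to this family. Stationarity says that $Z-L_\beta$ is orthogonal to all kernels with zero row integrals. So $Z-L_\beta=b\oplus b$ with $b$ bounded, which is (R1).

On this family the extra term in $G$ equals $2\int b\,d_W(1+\nu)$. It is affine and does not affect the Hessian. When $h=0$, the first-order part of $a$ has $L^2$ norm $O(\|\Phi[\nu]\|)$. Lemma 8 gives (R3), because we imposed only finitely many linear conditions on $\nu$. Proposition 6 applies again. ∎

## 3. Proof of the rigidity statement

### 3.1 Tools

Let $\mathbb D$ be the unit disc and $\mathbb G=\mathbb C\setminus i\pi(2\mathbb Z+1)$. The universal cover of $\mathbb G$ is $\mathbb D$, so $\mathbb G$ has a complete hyperbolic metric. A map between complex Banach spaces is *entire* if it is Fréchet holomorphic everywhere. Inner products are linear in the first variable. We use the following classical facts.

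**(F1) Kernels.** Write $P\succeq0$ if the kernel $P$ is positive semidefinite. Pointwise products of such kernels are positive semidefinite. The entire map $\operatorname{Exp}v=\bigoplus_j v^{\otimes j}/\sqrt{j!}$ satisfies $\langle\operatorname{Exp}v,\operatorname{Exp}w\rangle=e^{\langle v,w\rangle}$. If $\langle v(x),v(y)\rangle\preceq\langle w(x),w(y)\rangle$, then $v=Tw$ for a linear contraction $T$.

**(F2) Carleman's determinant** [Si, Ch. 9]. On Hilbert–Schmidt operators, $\det_2(I-T)$ is entire and is nonzero exactly when $I-T$ is invertible. The map $\det_2(I-T)\,(I-T)^{-1}$ extends to an entire map.

**(F3) Complex spaces** [Ko]. The common zero set of any family of holomorphic functions on a complex manifold is a complex space, and is locally connected. In a connected complex space, any two points are joined by a finite chain of holomorphic discs. The Kobayashi pseudodistance is continuous, and holomorphic maps do not increase it.

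**(F4) Fatou and Privalov** [Zy, Ch. XIV]. If a holomorphic function on $\mathbb D$ is nontangentially bounded at each point of a boundary set, it has nontangential limits a.e. on that set. If it has nontangential limit $0$ on a set of positive measure, it vanishes identically.

**(F5) Ax's theorem** [Ax]. Let $z_1,\dots,z_r$, with $r\ge1$, be holomorphic on a disc and $\mathbb Q$-linearly independent modulo constants. Then $\mathbb C(z_1,\dots,z_r,e^{z_1},\dots,e^{z_r})$ has transcendence degree at least $r+1$ over $\mathbb C$.

**Lemma 9.** Let $b,z_1,\dots,z_m$ be holomorphic on a disc, with each $z_j$ taking values in $\mathbb G$, and put $w_j=\sigma(z_j)$. Suppose $z_j=b+P_j(w_1,\dots,w_m)$ for polynomials $P_j$. Suppose also that either $b=0$, or $\sum c_jw_j$ is constant for some $c_j>0$. Then all $z_j$ are constant.

*Proof.* Otherwise, let $z_1,\dots,z_r$ be a $\mathbb Q$-basis of their span modulo constants, and write $z_j=\text{const}+\sum_{i\le r}q_{ji}z_i$. All $w_j$ are algebraic over $\mathbb C(e^{z_1},\dots,e^{z_r})$. By (F5), the functions $b,e^{z_1},\dots,e^{z_r}$ are algebraically independent. In particular $b\ne0$.

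Since $(1-\sum_iq_{ji})b\in\mathbb C[w]$, we have $\sum_iq_{ji}=1$ for every $j$. Let $n$ be a common denominator of the $q_{ji}$. Each $e^{z_j}$ is a nonzero multiple of a Laurent monomial of total degree $n$ in the algebraically independent variables $e^{z_i/n}$. So $\sum c_jw_j=\text{const}$ is an identity of rational functions. Scaling all variables to $0$ and to $\infty$ shows that the constant equals both $0$ and $\sum c_j$, a contradiction. ∎

The next lemma uses the mechanism behind the description of extreme points of the unit ball of $H^\infty$ [dLR].

**Lemma 10.** Let $Y$ be a connected complex space and $Z\subset Y$ a compact set. Let $\Lambda:\mathbb D\times Y\to\mathbb G$ be holomorphic in $(\omega,\bar y)$, with $\Lambda(\omega_0,\cdot)$ nonconstant for some $\omega_0$. Then at almost every point of $\partial\mathbb D$, the function $\Lambda(\omega,\cdot)$ has a nontangential limit in $C(Z)$, with values in $\mathbb G$.

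*Proof.* By (F3) there is a disc $\alpha:\mathbb D\to Y$ such that $\Lambda(\omega_0,\alpha(\bar\tau))$ has nonzero derivative at $\tau=0$. Lift $\Lambda(\omega,\alpha(\bar\tau))$ to a holomorphic map $h:\mathbb D^2\to\mathbb D$. The Schwarz–Pick lemma gives
$$|\partial_\tau h(\omega,0)|\le1-|h(\omega,0)|^2 .$$
The function $\partial_\tau h(\cdot,0)$ is bounded and not identically zero. By (F4), the nontangential limit of $h(\cdot,0)$ lies in the open disc a.e. Hence $\Lambda(\cdot,\alpha(0))$ has a nontangential limit in $\mathbb G$ a.e.

Each map $\Lambda(\omega,\cdot)$ is $1$-Lipschitz from the Kobayashi pseudodistance to the hyperbolic metric. So along nontangential approach to such a boundary point, these maps send $Z$ into a fixed compact subset of $\mathbb G$ and are equicontinuous on $Z$. Apply (F4) to $\Lambda(\cdot,y)$ for $y$ in a countable dense subset of $Z$. Equicontinuity makes the convergence uniform. ∎

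### 3.2 Proof of Proposition 6

**Step 1. A compact space of rows.**

Let $\mu$ be the law of $\iota(x)=(b(x),W_x)\in\mathbb R\times L^2$, and let $X$ be its support. The operator $v\mapsto\langle A_0v,\Phi(W_\cdot)\rangle$ from $\mathcal H_0$ to $L^2$ is Hilbert–Schmidt, and $\sigma$ is Lipschitz on $\mathbb R$. By (R1), $X$ is compact.

The right side of (R1) defines a continuous kernel on $X\times X$ whose pullback is $W$. Composition with $\iota$ embeds $L^2(X,\mu)$ isometrically in $L^2[0,1]$, and sends the row of this kernel at $(b,f)\in X$ to $f$.

After compressing $A_0$, we may therefore work on $(X,\mu)$. Now $W$ and $b$ are continuous, (R1)–(R3) hold with no exceptional points, and $x$ is determined by $(b(x),W_x)$. We must prove that $X$ is finite. Suppose it is infinite.

**Step 2. An entire extension.**

From now on function spaces are complex. Identify $x\in X$ with $(b(x),K(x,\cdot))\in E_0:=\mathbb C\times C(X)$. For $\rho=(b,\kappa)\in E_0$ put
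$$\phi(\rho)=\big(b,\kappa,\Phi(1-e^{-\kappa})\big)\in\mathcal H:=\mathbb C\oplus L^2(\mu)\oplus\mathcal H_0 .$$
For a suitable bounded self-adjoint $A$ we can write
$$L(\rho,\rho'):=b+\overline{b'}+\langle A_0\Phi(1-e^{-\kappa}),\Phi(1-e^{-\kappa'})\rangle=\langle A\phi(\rho),\phi(\rho')\rangle .$$
By (R1), $e^K=1+e^L$ on $X\times X$.

By (R3), the continuous kernel $K(x,y)-C_0\langle\Phi(W_x),\Phi(W_y)\rangle$ has finitely many positive eigenvalues. The eigenvalue equation expresses each corresponding eigenfunction as a bounded linear functional of $\phi(x)$. Put $B=C_1\langle\phi,\phi\rangle$ with $C_1$ large. Since $\mu$ has full support, on $X$ we have
$$N:=B-K\succeq0,\qquad N+L\succeq0 .$$
The key identity is
$$e^B=e^N+e^{N+L}.$$
It gives $N\preceq e^N\preceq e^B$. By (F1), $N(x,y)=\langle\mathbf n(x),\mathbf n(y)\rangle$, where $\mathbf n=T\operatorname{Exp}(\sqrt{C_1}\,\phi)$ for a contraction $T$. The map $\mathbf n$ is entire on $E_0$. We use it to extend $N$ and $K=B-N$ to $E_0\times E_0$.

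Let $Y\subset E_0$ be the common zero set of all entire functions that vanish on $X$. Extending identities from $X$ to $Y$ one variable at a time, we obtain
$$e^K=1+e^L\ \text{ on }Y\times Y,\qquad \kappa(y)=K(\rho,y)\ \text{ for }\rho=(b,\kappa)\in Y,\ y\in X.\tag{3}$$
By (R2), either $b=0$ on $Y$, or $\int(1-e^{-\kappa})\,d\mu$ takes finitely many values on $Y$.

By (3), the entire map $\rho\mapsto e^\kappa-1-e^{L(\rho,\cdot)}\in C(X)$ vanishes on $Y$. Its derivative is $(\dot b,\dot\kappa)\mapsto e^\kappa\dot\kappa$ plus an operator that is compact by Arzelà–Ascoli. So the derivative is Fredholm. By the implicit function theorem, $Y$ lies locally in a finite-dimensional complex submanifold. Thus $Y$ is a complex space.

The compact set $X$ meets only finitely many components $Y_1,\dots,Y_m$ of $Y$. Each $X_j=X\cap Y_j$ is open and closed in $X$. Since $X$ is infinite, one of these components, say $Y_1$, contains a nonconstant holomorphic disc
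$$\rho(s)=(b(s),\kappa_s),\qquad s\in\Delta .$$
We will freely replace $\Delta$ by smaller discs.

**Step 3. Coordinates to which Lemma 10 applies.**

Call $Y_j$ *active* if $L(\rho(s),\cdot)$ is nonconstant on $Y_j$ for some $s$. After shrinking $\Delta$, this holds for all $s$. Let $Y'$ be the union of the active components, let $X'=X\cap Y'$, and put $g_s=\kappa_s|_{X'}$. On each inactive $X_j$ the function $\kappa_s$ is constant, by (3) and the connectedness of $Y_j$.

We claim that $g_s(y_0)$ is nonconstant in $s$ for some $y_0\in X'$. Otherwise, the values $z_j(s)$ of $L(\rho(s),\cdot)$ on the inactive components satisfy the hypotheses of Lemma 9, with $c_j=\mu(X_j)$. Then $\kappa_s$ is independent of $s$. By (3) so is $b(s)$, a contradiction.

Lemma 10 gives no control on inactive components, so we now eliminate those coordinates. Expanding tensor powers gives a finite sum
$$\phi(\rho(s))=\sum_i v_i(s)\,\phi_i(g_s),\tag{4}$$
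with $v_i$ holomorphic scalar functions and $\phi_i:C(X')\to\mathcal H$ entire. Each derivative $d\phi_i(g)$ extends to a bounded operator $L^2(X')\to\mathcal H$ that is entire in $g$. Composing with an orthogonal projection, we may assume that every $\phi_i$ takes values in the closed span $\mathcal H_1$ of $\phi(Y_1)$.

Regard $(\langle A\phi_i(g_s),\phi(y)\rangle)_{y\in Y'}$ as a vector over the field of meromorphic functions on $\Delta$. Reorder so that the vectors with $i\le r$ form a basis of the span. There are then $y_1,\dots,y_r\in Y'$ such that
$$\delta(g)=\det\big(\langle A\phi_i(g),\phi(y_j)\rangle\big)_{i,j\le r}$$
does not vanish identically along $g_s$. Shrink $\Delta$ so that $\delta(g_s)\ne0$.

On the Banach space $E=\mathbb C^r\times C(X')$ define the entire maps
$$\psi(a,g)=\sum_{i\le r}a_i\phi_i(g),\qquad \Lambda_y=\langle A\psi,\phi(y)\rangle\quad(y\in Y').$$
By (4) and Cramer's rule, there is a holomorphic curve $p(s)=(a(s),g_s)$ in $E$ with
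$$L(\rho(s),y)=\Lambda_y(p(s))\qquad(y\in Y').\tag{5}$$

There are also an entire Hilbert-space-valued map $\chi$ on $E$ and a bounded self-adjoint $A'$ such that
$$L(\rho(s),\rho(s'))=\langle A'\chi(p(s)),\chi(p(s'))\rangle .\tag{6}$$
Indeed, if $Y_1$ is active, (5) says that $A(\phi(\rho(s))-\psi(p(s)))\perp\mathcal H_1$. Using this in each variable gives (6) with $\chi=\psi$ and $A'=A$. If $Y_1$ is inactive, the left side is Hermitian and independent of $s'$, so it is a real constant.

**Step 4. A finiteness property.**

Call a map from $\Delta$ to a Banach space *tame* if it is a finite sum $\sum_iu_i(s)F_i(p(s))$, with $u_i$ holomorphic scalar functions and $F_i$ entire on $E$. Sums and continuous bilinear products of tame maps are tame. By (4), $\phi\circ\rho$ is tame. Dots denote derivatives in $s$.

*Claim A: after shrinking $\Delta$, $\dot p$ is tame.*

The finitely many coordinates of $\dot a$ are tame by definition. Differentiating $e^{g_s(y)}=1+e^{\Lambda_y(p(s))}$ gives
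$$\dot g=\eta+\mathcal K(p)\dot g .\tag{7}$$
Here $\eta$ is tame with values in $C(X')$, and $\mathcal K$ is an entire map from $E$ to the bounded operators $L^2(X')\to C(X')$. Viewed on $L^2(X')$, any such operator has Hilbert–Schmidt norm at most its operator norm into $C(X')$.

Choose a finite-rank operator $Q$ such that $I-\mathcal K(p(s))+Q$ is invertible on a smaller disc. The map $\eta+Q\dot g$ is tame. By (F2),
$$\dot g=(I-\mathcal K(p)+Q)^{-1}(\eta+Q\dot g)$$
is tame with values in $L^2(X')$. By (7), it is then tame with values in $C(X')$. This proves Claim A. By the chain rule, derivatives of tame maps are tame.

*Claim B: the derivative of $\mathbf n\circ\rho$ is tame.*

Call a kernel on $\Delta\times\Delta$ tame if it equals $\langle v(s),w(s')\rangle$ for tame $v,w$. Tame kernels are closed under sums, products, $\partial=\partial_s$ and $\bar\partial=\partial_{\bar s'}$. Pull back $B,K,L,N$ by $\rho$. Then $B$ is tame.

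Let $B_1=\|A'\|\langle\chi\circ p,\chi\circ p\rangle$. By (6), both $B_1$ and $B_1+L$ have the form $\langle F\circ p,F\circ p\rangle$ with $F$ entire. By (F1), the kernel
$$P=e^{B_1}+e^{B_1+L}$$
is tame and satisfies $P\succeq1$. By (3), $P=e^{B_1+B-N}$. Therefore
$$P^2\,\partial\bar\partial N=P^2\,\partial\bar\partial(B_1+B)-P\,\partial\bar\partial P+\partial P\,\bar\partial P$$
is a Hermitian tame kernel, say $\langle v,w\rangle$. The kernel $\partial\bar\partial N$ is the Gram kernel of the derivative of $\mathbf n\circ\rho$. Since $P^2\succeq1$,
$$0\preceq\partial\bar\partial N\preceq P^2\,\partial\bar\partial N\preceq\langle v\oplus w,\,v\oplus w\rangle .$$
By (F1), that derivative is a bounded linear image of $v\oplus w$. This proves Claim B.

Since $K=C_1\langle\phi,\phi\rangle-\langle\mathbf n,\mathbf n\rangle$, the two claims give finite sums
$$\dot p=\sum_iu_i\,\xi_i(p),\qquad \partial_sK(\rho(s),y)=\sum_iu_i\,F_{i,y}(p)\quad(y\in Y').\tag{8}$$
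The maps $\xi_i:E\to E$ and $F_{i,y}:E\to\mathbb C$ are entire, and the finitely many functions $u_i$ **do not depend on $y$**.

**Step 5. An entire vector field.**

The functions $F\circ p$, with $F:E\to\mathbb C$ entire, form an integral domain. Its fraction field $\mathcal M$ is a subfield of the meromorphic functions on $\Delta$. Let $\mathcal I$ be the ideal of entire $F$ with $F\circ p=0$. Define the linear functional $\zeta(a,g)=g(y_0)$.

The derivative $(\zeta\circ p)'$ is not identically zero. Choose an $\mathcal M$-linear map $\pi$ from the meromorphic functions on $\Delta$ to $\mathcal M$ that does not annihilate it. After multiplying $\pi$ by a common denominator, we have $\pi(u_i)=c_i\circ p$ with $c_i$ entire. Put
$$\xi=\sum_ic_i\xi_i,\qquad F_y=\sum_ic_iF_{i,y},\qquad\theta_y=1+e^{\Lambda_y}.$$
Write $\xi F$ for the derivative of $F$ along the vector field $\xi$. By (8), $\pi((F\circ p)')=(\xi F)\circ p$ for every entire $F$. By (3), (5) and (8),
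$$(\theta_y\circ p)'=\sum_iu_i\,(F_{i,y}\theta_y)\circ p .$$
Applying $\pi$, we conclude that
$$\xi\mathcal I\subset\mathcal I,\qquad \xi\zeta\notin\mathcal I,\qquad \xi\theta_y-F_y\theta_y\in\mathcal I\quad(y\in Y').\tag{9}$$

**Step 6. The maximal solution.**

Let $\mathcal U\subset E$ be the open set where $\xi\zeta\ne0$ and $\delta\ne0$. Choose $s_0$ with $p(s_0)\in\mathcal U$. In $\mathcal U$ consider the holomorphic differential equation
$$\frac{dq}{d\lambda}=\frac{\xi(q)}{(\xi\zeta)(q)},\qquad q(\lambda_0)=p(s_0),\quad\lambda_0=\zeta(p(s_0)).\tag{10}$$
Its solution satisfies $\zeta(q)=\lambda$. Let $\Omega$ be the universal cover of the Riemann surface of all $\mathcal U$-valued analytic continuations of this solution. We regard $q=(a,g)$ and $\lambda$ as maps on $\Omega$.

If $F\in\mathcal I$, then $\xi^jF(p(s_0))=0$ for all $j\ge0$ by (9). Hence $F\circ q=0$. In particular,
$$e^{g(y)}=1+e^{\Lambda_y(q)}\quad\text{on }\Omega,\text{ for }y\in X'.\tag{11}$$
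Also by (9), each $\theta_y\circ q$ solves a homogeneous linear differential equation with holomorphic coefficient. It is nonzero at the initial point, so it has no zeros. Thus $\Lambda_y\circ q$ takes values in $\mathbb G$ for every $y\in Y'$.

By (11), $\Lambda_{y_0}\circ q$ is nonconstant. By uniformization and Picard's theorem, we may identify $\Omega$ with $\mathbb D$.

At the initial point, $y\mapsto\Lambda_y(q)$ is nonconstant on every active component. Lemma 10 therefore applies on each of them. At almost every point of $\partial\mathbb D$, we obtain the following nontangential limits in turn.

1. The functions $\Lambda_y(q)$ converge in $\mathbb G$, uniformly for $y\in X'\cup\{y_1,\dots,y_r\}$.
2. By (11), $e^g$ converges in $C(X')$ to a nowhere vanishing function. Truncated Stolz angles are connected, so $g$ also converges in $C(X')$.
3. Hence $\delta(g)$ converges, and its limit is nonzero by (F4).
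4. Cramer's rule recovers $a$ from $g$ and the $\Lambda_{y_j}(q)$. So $q$ converges in $E$.
5. Hence $(\xi\zeta)(q)$ converges, and its limit is nonzero by (F4).

There is therefore a radius of $\mathbb D$ along which $q$ tends to a point $q_*\in\mathcal U$.

For some $\varepsilon>0$, the solution of the equation in (10) through any point $q'$ near $q_*$ exists in $\mathcal U$ on the disc $|\lambda-\zeta(q')|<\varepsilon$. Choose $q'$ so far along our radius that $\lambda$ thereafter stays within $\varepsilon/2$ of $\zeta(q')$. This local solution lifts to a section of $\lambda:\Omega\to\mathbb C$ over the disc. By uniqueness of path lifting, the rest of the radius lies in the image of the closed disc of radius $\varepsilon/2$.

So a radius of $\mathbb D$ stays in a compact subset of $\mathbb D$. This contradiction proves Proposition 6. ∎

## 4. The uniform bound in Theorem 5(a)

Suppose that $W_n$ are $C$-calm step functions whose numbers of distinct rows tend to infinity. After passing to a subsequence and relabelling, $W_n\to W\in\mathcal C$ in cut norm. Testing (1) for $W_n$ with $U=W$, and using upper semicontinuity, gives $S(W_n)\to S(W)$. Hence $W$ is $C$-calm. It is therefore a step function bounded away from $0$ and $1$.

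Since $S_0''\le-4$,
$$S(W_n)\le S(W)+\iint S_0'(W)(W_n-W)-2\|W_n-W\|_2^2 .$$
It follows that $W_n\to W$ in $L^2$.

By Section 2, for a.e. $x$,
$$W_{n,x}=\sigma\big(b_n(x)+b_n+T_n\Phi(W_{n,x})\big),$$
where $T_nv(y)=\langle A_{0,n}v,\Phi(W_{n,y})\rangle$ comes from (2) with multipliers $|\beta_n|\le C$. We may assume that $\beta_n$ converges and that $W_n\to W$ a.e.

The kernel of $T_n$ consists of integrals of products of values of $W_n$. So the $T_n$ are uniformly bounded as maps $\mathcal H_0\to L^\infty$, and they converge in norm as maps $\mathcal H_0\to L^2$. The limit $T$ takes values in the functions constant on the blocks of $W$.

If $\mathcal C$ is the set of all graphons, then $b_n=0$ and we put $b=0$. If $\mathcal C=\mathcal W_D$, then along a further subsequence $b_n\oplus b_n$ converges a.e. So $b_n$ converges a.e. to a function $b$ constant on the blocks of $W$. The $b_n$ are uniformly bounded, because the degrees stay away from $0$ and $1$.

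For $(u,v)\in\mathbb C\times\mathcal H_0$, put $f_n=\sigma(u+b_n+T_nv)$. In the two cases define, respectively,
$$\Psi_n(u,v)=\big(0,\Phi(f_n)\big)\qquad\text{or}\qquad\Psi_n(u,v)=\Big(u+\int f_n-d,\ \Phi(f_n)\Big).$$
In the second case we treat each of the finitely many values $d$ of $D$ separately. Distinct rows of $W_n$ (of degree $d$) give distinct real fixed points $(b_n(x),\Phi(W_{n,x}))$, all in a fixed bounded set.

The maps $\Psi_n$ are holomorphic on a common region $|\operatorname{Im}u|+\|\operatorname{Im}v\|<\varepsilon$. They converge uniformly on bounded subsets to the analogous map $\Psi$ defined by $b$ and $T$. Its range lies in a finite-dimensional space $V$.

The fixed points of $\Psi$ form an analytic set in $V$. By Lemma 9, applied to the values of $u+b+Tv$ on the blocks, this set contains no nonconstant disc. So it is discrete. The fixed points given by rows of $W_n$ therefore approach a finite set of real fixed points of $\Psi$.

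Near one of these, decompose the variable as $z'+z''\in V\oplus V^\perp$. The $V^\perp$ component of $\Psi_n$ tends to zero, and so does its derivative by the Cauchy estimates. By the contraction principle, the $V^\perp$ component of the fixed point equation has a unique small solution $z''_n(z')$. It is holomorphic and tends to zero uniformly.

The remaining equation in $V$ converges uniformly to $z'=\Psi(z')$, which has an isolated solution. By Rouché's theorem in several variables, the number of nearby solutions is eventually at most the multiplicity of that solution. Thus the number of distinct rows of $W_n$ is bounded, a contradiction. Theorem 5 is proved. ∎

## 5. Proofs of Theorems 1, 2 and 4

**Theorem 1.** Let $\varphi$ be the minimum in the upper tail problem. We claim that, locally uniformly in $(p,r)$,
$$\varphi\le I_p(U)+C\,(r-t(H,U))_+\qquad\text{for all }U.\tag{12}$$
Put $t=t(H,U)$ and $v=|V(H)|$. Form $U_\varepsilon$ by shrinking $U$ to measure $1-\varepsilon$ and adding a set of measure $\varepsilon$ joined to everything. Then $I_p(U_\varepsilon)\le I_p(U)+O(\varepsilon)$, and
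$$t(H,U_\varepsilon)\ge(1-\varepsilon)^vt+\varepsilon(1-\varepsilon)^{v-1}\sum_{u\in V(H)}t(H-u,U).$$
Each edge lies in $v-2$ of the graphs $H-u$, and $U\le1$. The Loomis–Whitney inequality therefore gives $t^{v-1}\le\prod_ut(H-u,U)$. By the arithmetic–geometric mean inequality,
$$t(H,U_\varepsilon)\ge t+\varepsilon v\,(t^{1-1/v}-t)-O(\varepsilon^2).$$
If $r-t$ is small and positive, some $\varepsilon=O(r-t)$ makes $U_\varepsilon$ feasible. If $r-t$ is not small, (12) holds because $\varphi$ is bounded. This proves (12).

For the lower tail, when $t>r$, add an isolated set of measure $\varepsilon=1-r/t$ instead. This gives (12) with $(t-r)_+$ in place of $(r-t)_+$.

In both cases every minimizer is calm for the pair of graphs $(K_2,H)$, with a locally bounded constant. Theorem 5(a) bounds the number of blocks.

On a compact box, the optimal value is thus an optimum over finitely many block sizes and block values. It is therefore definable in the real exponential field. Analytic cell decomposition [vdDM] says that every such function is piecewise analytic. ∎

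**Theorem 2.** Every maximizer is $2|\beta|$-calm. Apply Theorem 5(a) and the same definability argument. ∎

**Theorem 4.** On the feasible range, the maximal entropy $s_D(r)$ is bounded and monotone, so it is differentiable a.e. At a point $r$ of differentiability there is $C$ with $s_D(r')\le s_D(r)+C(r-r')_+$ for all feasible $r'$. Since $S(U)\le s_D(t(H,U))$ for $U\in\mathcal W_D$, every maximizer at $r$ is $C$-calm in $\mathcal W_D$. Theorem 5(a) applies. The lower tail is identical. ∎

To connect this with [DS], recall that their rate function on $\mathcal W_D$ is the lower semicontinuous envelope, over relabellings, of relative entropy with respect to $\sigma(\gamma\oplus\gamma)$, for a certain bounded function $\gamma$. This relative entropy equals $-\frac12S(W)-\int\gamma\,d_W$ plus a constant. The supremum of $\int\gamma\,d_W$ over relabellings is a continuous function of the degree distribution. So on $\mathcal W_D$ the rate function is a constant minus $S/2$.

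## 6. Proof of Theorem 3

Write $e$ and $t$ for edge and triangle density. A *maximizer* is a graphon that maximizes $S$ given its own values of $e$ and $t$. We write $|\cdot|$ for Lebesgue measure and ignore null sets.

Maximizers with the least possible $t$ for their $e$, including triangle-free maximizers, are step functions by [RS1, Theorems 4.1 and 4.2], which use [PR]. Those with the greatest possible $t$ are single cliques, by the equality case of $t\le\|W\|_2^3\le e^{3/2}$.

Suppose that $W$ is a maximizer and not a step function. Then $t$ is not extreme. Interpolating between the extreme graphons and the constant $e$ gives a graphon with the same densities and positive entropy. So $R=\{0<W<1\}$ has positive measure. Let $R_x$ be its sections, and put $\Gamma(x,y)=\langle W_x,W_y\rangle$.

By Theorem 5(b), $W$ is singular. Hence for some $c$, the function $\Xi=t-3ce$ is stationary on $\mathcal V$. In particular $\Gamma=c$ on $R$, and $0\le c<1$. Also $\Gamma\not\equiv c$, since otherwise the spectral theorem would make $W$ constant.

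Fix $h_0\ge0$ with $(h_0,0)\in\mathcal V$ and $\iint h_0=1$. Call a bounded symmetric $h$ *inward* if it vanishes on $R$, is nonnegative where $W=0$, and is nonpositive where $W=1$.

**Step 1. A first-order condition.** The derivative of $\Xi$ along $h$ is $3\iint(\Gamma-c)h$. Suppose it takes both signs on inward kernels. For small $\delta$, some convex combination $h$ of two fixed such kernels makes $W+\delta(h-h_0\iint h)$ have the same $e$ and $t$ as $W$. Its entropy is larger, by an amount of order $\delta\log(1/\delta)$. This is impossible.

So there is a sign $\varsigma\in\{1,-1\}$ such that
$$W=0\text{ where }\varsigma(\Gamma-c)>0,\qquad W=1\text{ where }\varsigma(\Gamma-c)<0.\tag{13}$$
Fix an inward $h_+$ with $\varsigma\iint(\Gamma-c)h_+>0$.

**Step 2. A second-order condition.** Let $h=h_1+h_2$, where $(h_1,\nu)\in\mathcal V$ and $h_2$ is inward and supported in $\{\Gamma=c\}$. Assume $\iint h+2\int d_W\nu=0$. The first-order terms of $e$ and $\Xi$ along $(h,\nu)$ vanish. The second-order term of $\Xi$ is $3Q$, where
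$$Q=\iiint h(x,y)h(x,z)W(y,z)+\iiint h(x,y)W(x,z)W(y,z)\nu(z)+\iint W(\Gamma-c)\,\nu(x)\nu(y).$$
We claim that
$$\varsigma Q\ge0.\tag{14}$$

Suppose not. If $h_2=0$, replace $(h,\nu)$ by its negative if necessary, so that the first variation of $S$ is nonnegative. Consider $W[\eta h+\eta^2(\lambda h_++\theta h_0),\eta\nu]$.

The changes in $e$ and $\Xi$, divided by $\eta^2$, are polynomials in $(\eta,\lambda,\theta)$. At $\eta=0$ they are affine in $(\lambda,\theta)$ and have a nondegenerate common zero with $\lambda>0$. By the implicit function theorem, both constraints can be met for small $\eta>0$.

If $h_2\ne0$, the entropy gain of order $\eta\log(1/\eta)$ exceeds the $O(\eta)$ loss. If $h_2=0$, the gain of order $\eta^2\log(1/\eta)$ exceeds the $O(\eta^2)$ loss. This proves (14).

Now apply (14) with $\nu=0$ to $h(x,y)=\epsilon_n(x)a(x,y)+\epsilon_n(y)a(y,x)$, corrected by $o(1)h_0$ to have mean zero. Here $\epsilon_n$ are the Rademacher functions, and $a$ is bounded and supported in some $\{\varepsilon\le W\le1-\varepsilon\}$. As $n\to\infty$ we obtain
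$$\varsigma\iiint a(x,y)a(x,z)W(y,z)\ge0 .$$
Localizing in $x$ and using separability of $L^2$ gives:
$$\varsigma W\text{ is positive semidefinite on }L^2(R_x)\text{ for a.e. }x.\tag{15}$$

**Step 3. Common neighbourhoods.** In this step assume that
$$W=0\text{ on }R_x\times R_x\text{ for a.e. }x.\tag{16}$$
Then the first term of $Q$ vanishes whenever $h$ is supported in $R$. For fixed $\nu$, the form $Q$ is affine in $h$, and we may add to $h$ any $h'$ with $(h',0)\in\mathcal V$ and $\iint h'=0$. By (14), $\int W_xW_y\nu$ is therefore constant for $(x,y)\in R$. This also holds for $\nu=1$.

So the function $W_xW_y$ is the same for a.e. $(x,y)\in R$. By (16), it equals $1$ wherever it is positive. Thus there is a set $A$ with $|A|=c$ such that
$$W_xW_y=1_A\quad\text{for }(x,y)\in R.\tag{17}$$
Put $U=[0,1]\setminus A$. By (17) and symmetry, $R\subset U\times U$.

Take $\nu$ supported in $U$ and $h=-2(\int d_W\nu)h_0$. By (13), (14) and (17), the kernel
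$$M=\big(\varsigma(c-\Gamma)\big)_+$$
satisfies $\iint M\,\nu(x)\nu(y)\le0$ for all mean-zero $\nu$ on $U$. It is a continuous function of the two rows in $L^2$. Hence, off a null set of vertices, it is conditionally negative definite on $U$ in the pointwise sense.

**Step 4. The sign is $+1$.** Suppose $\varsigma=-1$. Since $W\ge0$, (15) implies (16). Take $x\in U$ with $|R_x|>0$. By (17), $\Gamma(x,x)>c$. For $y\in U$ we have
$$0<M(x,x)+M(y,y)\le2M(x,y).$$
Hence $\Gamma(x,x)+\Gamma(y,y)\le2\Gamma(x,y)$, that is, $W_y=W_x$. So $W$ is constant on $U\times U$ and $R=U\times U$, contradicting (16).

Thus $\varsigma=1$. Moreover $c>0$, since otherwise (13) makes $W$ triangle-free.

**Step 5. Reduction to a graphon that is not a join.** Say that $W$ is a *join* of $m\ge2$ parts if $[0,1]$ has a partition into $m$ sets of positive measure with $W=1$ between different parts. Between the two smallest parts, (13) gives $1-2/m\le\Gamma\le c$. So $m$ is bounded.

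If $W$ is a join, take a decomposition with $m$ maximal. Each rescaled part is a maximizer, because the densities and entropy of a join are determined by the sizes, densities and entropies of its parts. Some part is not a step function. Replacing $W$ by that part and repeating Steps 1–4, we may assume that **$W$ is not a join**.

**Step 6. Almost every row satisfies $\|W_x\|_2^2>c$.** Let $V_+=\{x:\|W_x\|_2^2>c\}$. Partition $V_+$ into countably many sets $I$ whose rows are so close in $L^2$ that $\Gamma>c$ on $I\times I$. By (13) these sets are *independent*, meaning $W=0$ on $I\times I$. By (15), it follows that
$$W=0\quad\text{on }(R_x\cap V_+)\times R_x.\tag{18}$$

Suppose the complement of $V_+$ has positive measure. Take a typical $x$ in it and put $O=\{W_x=1\}$. By (13), $\Gamma(x,y)\ge c$ for $y\notin O$.

If $|R_x|=0$, then $\int_OW_y\ge c\ge|O|$ for $y\notin O$. So $|O|=c$, and $O$ is completely joined to its complement. This is excluded.

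If $|R_x|>0$, then $|O|<c$. So for $y\notin O$, the row $W_y$ cannot vanish on $R_x$. By (18), $R_x\cap V_+$ is null. For $y\in R_x$ we then have $\|W_x-W_y\|_2^2\le c+c-2c=0$.

Thus all rows in $R_x$ equal $W_x$. Any $z$ with $W_x(z)=0$ would have $W_z=0$ on $R_x$, which we have just ruled out. So $W$ is constant on $R_x\times R_x$, and $R_x$ is completely joined to its complement. Then $W$ is constant or a join, and both are excluded.

Hence $V_+$ has full measure. By (18), condition (16) holds and Step 3 applies.

**Step 7. Conclusion.** The kernel $M=(c-\Gamma)_+$ vanishes on the diagonal and is conditionally negative definite on $U$. So $\sqrt M$ is a pseudometric on $U$.

For a typical $(x,y)\in R$ we have $M(x,y)=0$. By (17), every $z\in U$ has $W(x,z)=0$ or $W(y,z)=0$. By (13), $M(x,z)=0$ or $M(y,z)=0$. Therefore $M=0$ on $U\times U$. Using (13) again, $\Gamma=c$ wherever $W>0$ in $U\times U$.

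Let $I,I'\subset U$ be disjoint independent sets, and let $J$ be the part of $(I\times I')\cup(I'\times I)$ where $W=1$. The first term of $Q$ vanishes on the span of $h_0$ and $1_J$, by (16), (17) and independence.

Apply (14) with
$$\nu=\pm(1_A-c),\qquad h=\lambda\,(|J|h_0-1_J)-2\Big(\int d_W\nu\Big)h_0,$$
and let $\lambda\to\infty$. Since both signs are allowed, the coefficient of $\lambda$ in $Q$ vanishes. As $\Gamma=c$ on $R\cup J$, this says that
$$\iint_J\int_AW(x,z)W(y,z)\,dz\,dx\,dy=|J|\,|A| .$$
So $W_xW_y=1$ on $A$ for $(x,y)\in J$.

Since $U$ is a countable union of independent sets, this and (17) show that both ends of every edge inside $U$ are completely joined to $A$. Every $x\in U$ has a set of neighbours of positive measure in $U$, because $\|W_x\|_2^2>c=|A|$. Hence $W=1$ on $U\times A$.

As $0<|A|<1$, the graphon $W$ is a join. This contradiction proves Theorem 3. ∎
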